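\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak M}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem*{thma}{Theorem 1A}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
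\newtheorem{corollary}{Corollary}

\begin{document}

\title[Strange duality in every characteristic]{Strange duality for $K3$ surfaces in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strange duality for $K3$ surfaces over algebraically closed fields of arbitrary characteristic. For complexes which are semistable with respect to a suitable Bridgeland stability condition, the result covers every $K3$ surface and all orthogonal Mukai vectors of positive square, primitive or not, apart from the pairs of Hilbert--Chow type. For sheaves, it extends the generic duality theorem of Marian and Oprea to positive and mixed characteristic, without their bounds on ranks and dimensions. The proof is a residue calculation on a derived space of virtual dimension one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The strange duality morphism}

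Let $X$ be a $K3$ surface over an algebraically closed field $k$ of any characteristic. A sheaf or complex $E$ on $X$ has a Mukai vector
$$v(E)=(\rk E,\ c_1(E),\ \chi(E)-\rk E)\in \Lambda=\mathbb Z\oplus \Pic X\oplus \mathbb Z.$$
The even lattice $\Lambda$ carries the pairing $\langle x,y\rangle=x_2y_2-x_0y_4-x_4y_0$, for which $\chi(E,F)=-\langle v(E),v(F)\rangle$. We write $x^2=\langle x,x\rangle$ and $x^\vee=(x_0,-x_2,x_4)$.

Fix a polarization $H$ and two vectors $v,w$ of positive rank and positive degree such that
$$\chi(v\cdot w)=-\langle v^\vee,w\rangle=0.$$
Suppose that all semistable sheaves of these types are stable, and let $\m_v$, $\m_w$ be their moduli spaces. The locus
$$\Theta=\{(E,F):\ \mathbb H^0(E\otimes^{\mathbf L}F)\neq 0\}\subset \m_v\times\m_w$$
is cut out by a canonical section $\theta$ of a product $\Theta_w\boxtimes\Theta_v$ of determinant line bundles. This section defines the strange duality morphism
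$$\mathsf D:H^0(\m_v,\Theta_w)^\vee\to H^0(\m_w,\Theta_v),$$
which Le Potier's conjecture expects to be an isomorphism under suitable positivity assumptions.

The closest earlier result is due to Marian and Oprea \cite{MO2}. They prove the isomorphism for a generic complex $(X,H)$ and ranks $r\geq 2$, $s\geq 3$, when $c_1(v)=c_1(w)=H$, $\chi(v)\leq 0$, $\chi(w)\leq 0$, and
\begin{equation}\label{old}
v^2\geq 2(r-1)(r^2+1),\qquad w^2\geq 2(s-1)(s^2+1).
\end{equation}
They also treat $r=s=2$. Their method is to specialize to elliptic surfaces, and more cases on such surfaces are given in \cite{MO3}, \cite{C}, \cite{Ma}. Bayer and Macr\`i \cite[\S15]{BM2} formulate the duality for Bridgeland stable complexes and study it when one vector is isotropic. All of this work is in characteristic zero.

\begin{question}
Does strange duality hold for $K3$ surfaces in characteristic $p$?
\end{question}

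Lifting to characteristic zero does not settle this. In the absence of Kodaira vanishing the spaces of sections might jump modulo $p$, and even if they do not, the determinant of $\mathsf D$ might be divisible by $p$. We show that, in a wide range, neither happens for any prime.

\subsection{Results}

We begin with sheaves.

\begin{theorem}\label{sheaves}
Let $(X,H)$ be a polarized $K3$ surface in any characteristic such that $H^2$ divides $H\cdot D$ for every divisor $D$; for instance, $\Pic X=\mathbb ZH$. Let $v,w$ be Mukai vectors of positive rank and positive square with $\chi(v\cdot w)=0$, such that
\begin{itemize}
\item[(i)] $c_1(v)=c_1(w)=H$,
\item[(ii)] $\chi(v)+\chi(w)\leq 0$.
\end{itemize}
Then $\Theta$ is a divisor and $\mathsf D$ is an isomorphism. The bundles $\Theta_w,\Theta_v$ have no higher cohomology, and their spaces of sections have dimension $\binom{a+b}{a}$, where $2a=v^2+2$ and $2b=w^2+2$.
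\end{theorem}

The duality also holds integrally.

\begin{thma}
The moduli stack over $\mathbb Z$ of primitively polarized $K3$ surfaces has an open substack, containing all the surfaces of Theorem \ref{sheaves}, on which the conclusions of that theorem hold. \'Etale locally on this substack, the two spaces of sections form vector bundles, and $\mathsf D$ is an isomorphism of vector bundles.
\end{thma}

Over $\mathbb C$, these statements contain Theorems 1 and 1A of \cite{MO2}, and dispense with \eqref{old} and with the restrictions on the ranks. In odd characteristic the generic polarized $K3$ surface has Picard group $\mathbb ZH$ by \cite{Og}, so the open substack is dense in the corresponding fibers.

To reach all $K3$ surfaces, including the supersingular ones, and arbitrary first Chern classes, we pass to complexes. It is convenient to replace $v^\vee$ by $v$, so we now consider $v,w\in\Lambda$ with
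\begin{equation}\label{orth}
\langle v,w\rangle=0,\qquad v^2>0,\qquad w^2>0.
\end{equation}
Let $\sigma=(Z,\cP)$ lie in Bridgeland's component $\Stab^\dagger(X)$ of the space of stability conditions, and suppose that $Z(v),Z(w)$ have phases $\phi<\psi<\phi+1$. Let $\M_v,\M_w$ be the stacks of semistable objects with these classes and phases. For $(E,F)\in\M_v\times\M_w$, the complex $\RHom(E,F)$ lives in degrees $0$ and $1$. Its determinant $\theta$ vanishes on the locus $\Theta$ where $\Hom(E,F)\neq0$. In the situations below, $\theta$ is again a section of a product $\Theta_w\boxtimes\Theta_v$, and gives
$$\mathsf D:H^0(\M_v,\Theta_w)^\vee\to H^0(\M_w,\Theta_v).$$

The pair $(v,w)$ has a natural central charge
$$Z_0(x)=\frac{\langle x,v\rangle}{v^2}+\sqrt{-1}\,\frac{\langle x,w\rangle}{w^2}.$$
After changing the sign of $w$ if necessary, $Z_0$ is a limit of central charges from $\Stab^\dagger(X)$. We say that $(v,w)$ is of \emph{Hilbert--Chow type} if some $e\in\Lambda$ satisfies
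$$e^2=0,\qquad \{|\langle e,v\rangle|,\ |\langle e,w\rangle|\}=\{0,1\}.$$
The model is a vector of rank one paired with a vector of rank zero, with $e$ the class of a point.

\begin{theorem}\label{complexes}
Let $X$ be any $K3$ surface in any characteristic. Let $v,w$ satisfy \eqref{orth} and not be of Hilbert--Chow type. For every $\sigma\in\Stab^\dagger(X)$ whose central charge is equal or sufficiently close to $Z_0$, the locus $\Theta$ is a divisor and $\mathsf D$ is an isomorphism.
\end{theorem}

The vectors need not be primitive, and may be divisible by the characteristic. Theorems \ref{sheaves} and \ref{complexes} both come from one numerical criterion. Let $\Pi\subset\mathbb C$ be the closed parallelogram with vertices $0,Z(v),Z(w),Z(v+w)$. We call $\sigma$ \emph{admissible} for $(v,w)$ if $\phi<\psi<\phi+1$ and
\begin{equation}\label{adm}
\langle x,v+w-x\rangle\geq 2\quad\text{for all } x\in\Lambda\setminus\{0,v,w,v+w\}\text{ with }Z(x)\in\Pi.
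\end{equation}

\begin{theorem}\label{criterion}
Let $v,w$ satisfy \eqref{orth}, and let $\sigma$ be admissible. Then $\M_v$ and $\M_w$ are nonempty, $\Theta$ is a divisor, and $\mathsf D$ is an isomorphism.

If moreover all objects of $\M_v$ are stable, with moduli space $\m_v$, then $H^i(\m_v,\Theta_w)=0$ for $i\geq 2$. The same holds for $i=1$ provided that $H^1(\m_v,\cO)=0$.
\end{theorem}

We do not treat the pairs of Hilbert--Chow type, for which \eqref{adm} fails at $Z_0$. Nor do we prove the vanishing of $H^1(\m_v,\cO)$ in positive characteristic; the duality does not depend on it.

The proof shows that the sections $\theta_F=\theta(\cdot,F)$ span $H^0(\M_v,\Theta_w)$. Fix a general stable object $G$ of class $v+w$. The maps $\beta:E\to G$, with $E$ of class $v$, form a derived space of virtual dimension one. For a fixed $E_0\in\M_v$, the section $\theta(E_0,\Cone\beta)$ has a simple pole at the point $(E,\beta)=(E_0,0)$ of this space. The residue theorem then gives a formula of Cauchy type,
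$$s(E_0)=\Res\big(s(E)\,\theta(E_0,G/E)\big).$$
It applies to cohomology classes $s$ of any degree, and so it also replaces Kodaira vanishing.

Several ingredients are borrowed. The subobjects of a fixed object of class $v+w$ were used to study the duality on curves \cite{Be}, \cite{MO1}, for quivers \cite{DSW}, and on del Pezzo surfaces \cite{BGJ}. The description of the diagonal of a moduli space by an Ext complex goes back to Mukai; see \cite{Mk}, \cite{KLS}. We handle the trivial obstruction on a $K3$ surface with the determinant map of \cite{STV}, and strictly semistable objects with framings as in \cite{JS}. The dimension count in Lemma \ref{dense} is adapted from Crawley-Boevey \cite{CB}.

Section 2 contains the dimension estimates and constructs $G$. The residue formula and Theorems \ref{criterion} and \ref{complexes} are proved in Section 3. Section 4 deduces Theorems \ref{sheaves} and 1A.

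\section{Semistable objects and their subobjects}

\subsection{Stability conditions}

We use the following standard facts about $\sigma\in\Stab^\dagger(X)$. They originate in \cite{Br}, \cite{To}; for arbitrary ground fields see \cite{MYY}, \cite{BLM}.
\begin{itemize}
\item[(S1)] The kernel of $Z$ in $\Lambda_{\mathbb R}$ is negative definite. Since a stable object has $x^2\geq-2$, only finitely many classes $x$ of stable objects have $|Z(x)|$ below a given bound. The component $\Stab^\dagger(X)$ is preserved by $\widetilde{GL}{}_2^+(\mathbb R)$, by tensoring with line bundles, and by the spherical twist in $\cO_X$ (cf.\ \cite{Ha}).
\item[(S2)] Let $I$ be a point or an open interval of length less than $1$. The objects of $\cP(I)$ of a given class form an open substack, of finite type, of the stack of complexes. Stability is an open condition.
\item[(S3)] Let $P$ be an object of a heart $\cP(t,t+1]$. Its quotients of a given class, of phase less than $t+1$, form an algebraic space which is of finite type and universally closed over $k$ \cite[Lemma 21.21]{BLM}.
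\end{itemize}
We write $\M_x$ for the stack of semistable objects of class $x$, and $\m_x$ for the algebraic space of stable ones. The latter is smooth of dimension $x^2+2$.

\begin{lemma}\label{nonempty}
If $x^2>0$, then $\M_x$ is nonempty.
\end{lemma}

\begin{proof}
We follow \cite{To}, \cite{BM1}. Taking direct sums, we may assume that $x$ is primitive. By (S1), we may also assume that $x$ has positive rank and that $c_1(x)$ is an ample class lying on no wall for $x$. Lift $(X,c_1(x))$ to characteristic zero \cite{De}. Stable sheaves of class $x$ exist there \cite{Y}, and hence also on $X$, because the relative moduli space is projective \cite{La}. These sheaves are Bridgeland stable near the large volume limit \cite{Br}, \cite{MYY}. So the lemma holds on a nonempty open subset of $\Stab^\dagger(X)$.

Now let $\sigma_0$ be arbitrary, and let $\sigma$ be very general and close to $\sigma_0$. Stratify $\M_x(\sigma_0)$ by Harder--Narasimhan type with respect to $\sigma$. By Serre duality, $\Ext^2$ from a factor of lower phase to one of higher phase vanishes. In the Grothendieck ring of stacks we therefore have
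$$[\M_x(\sigma_0)]=\sum [\mathbb A^1]^{\sum_{i<j}\langle x_i,x_j\rangle}\prod_i[\M_{x_i}(\sigma)].$$
The sum is over unordered decompositions of $x$ into pairwise nonproportional classes $x_i$ of $\sigma_0$-semistable objects of the same $\sigma_0$-phase. The same formula holds for each $x_i$. By induction on the mass, $[\M_x(\sigma)]$ is independent of the very general $\sigma$ near $\sigma_0$. As $\Stab^\dagger(X)$ is connected, this class is the same for all very general $\sigma$. It is nonzero, since a nonempty stack has nonzero virtual Poincar\'e function. Finally, $\M_x(\sigma)\subset\M_x(\sigma_0)$.
\end{proof}

\subsection{The determinant map}\label{detmap}

Derived stacks are modelled on simplicial commutative $k$-algebras, and all functors on complexes are derived. Let $C$ be a perfect complex with amplitude in nonnegative degrees. We write $\Tot(C)$ for its space of sections, and $\mathbb P(C)$ for the space of line bundles equipped with a nowhere vanishing map to $C$. The latter is proper over the base. If $C$ has amplitude $[0,1]$, these spaces are quasi-smooth over the base, of virtual dimensions $\rk C$ and $\rk C-1$.

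If $C$ has amplitude $[0,1]$ and rank $0$, the determinant of its differential is a section $\theta(C)$ of $\det C^{-1}$. It commutes with pullback and is multiplicative in exact triangles. This remains so over derived bases, because the stack of such complexes and the stack of triangles of them are smooth.

The derived stack of perfect complexes on $X$ has tangent complex $\RHom(E,E)[1]$ at $E$ \cite{TV}. It maps to the derived Picard stack by the determinant, and the derivative of this map is the trace \cite[\S3]{STV}. (The construction given there does not use the characteristic; see also \cite{LO}.) Since $H^1(\cO_X)=0$ and $H^2(\cO_X)=k$, each component of the derived Picard stack is $B\mathbb G_m\times\bS$, where
$$\bS=\operatorname{Spec}(k\oplus k[1]).$$
We identify the components by tensoring with line bundles on $X$. Every family of complexes then has a determinant map $\delta$ from its base to $\bS$, and $\delta$ is additive in exact triangles.

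The trace $\Ext^2(E,E)\to H^2(\cO_X)$ is dual to $k\to\Hom(E,E)$. It is thus surjective for $E\neq0$, and bijective for stable $E$. Consequently, on the derived enhancement of any of the stacks in (S2), for the class $x$, the map $\delta$ is quasi-smooth of relative virtual dimension $x^2+1$. It is smooth at the stable objects.

\begin{lemma}\label{dense}
Let $\M$ be the stack of objects of class $x$ in $\cP(I)$, as in \textup{(S2)}. Assume that $\langle y,x-y\rangle\geq2$ whenever $y$ is the class of a stable factor of an object of $\M$ which is not stable. Then $\M$ is reduced of pure dimension $x^2+1$, the stable objects are dense in it, and it coincides with the derived fiber $\delta^{-1}(0)$.
\end{lemma}

\begin{proof}
It suffices to show that the objects which are not stable form a locus of dimension at most $x^2$. Indeed, the quasi-smooth stack $\delta^{-1}(0)$ then has its expected dimension. It is therefore classical and a local complete intersection, and it is generically smooth.

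Filter $E\in\M$ as follows. Set $E_0=0$. Choose a stable subobject $S_i$ of maximal phase in $E/E_{i-1}$, and let
$$E_i/E_{i-1}=S_i\otimes\Hom(S_i,E/E_{i-1})=S_i^{\oplus m_i}.$$
Put $y_i=v(S_i)$, $p_i=y_i^2/2+1\geq0$, and $z_i=\dim\Hom(S_i,E/E_i)$. Let $m_i'$ be the multiplicity $m_j$ at the next index $j>i$ with $S_j\cong S_i$, or zero if there is no such index. Then $z_i\leq m_i'$, since $S_i$ does not map to the factors in between. Also $\Hom(S_i,E/E_i)$ injects into $\Ext^1(S_i,S_i^{\oplus m_i})$, so $z_i=0$ if $p_i=0$. In all cases,
$$z_i\leq p_im_i'.$$

For fixed $S_i$ and $E/E_i$, the stack of extensions of $E/E_i$ by an object isomorphic to $S_i^{\oplus m_i}$ has dimension
$$m_i\langle y_i,v(E/E_i)\rangle+m_iz_i-m_i^2.$$
Let $\alpha$ run over the isomorphism classes among the $S_i$. Each moves in $2p_\alpha$ parameters. The filtered objects with given numerical data thus form a stack of dimension at most
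\begin{align*}
&\sum_\alpha 2p_\alpha+\sum_{i<j}m_im_j\langle y_i,y_j\rangle+\sum_i(m_iz_i-m_i^2)\\
&\qquad\leq\frac{x^2}2+\sum_\alpha p_\alpha\Big(2-\sum_{i\in\alpha}(m_i^2-m_im_i')\Big)\leq\frac{x^2}2+\sum_\alpha p_\alpha .
\end{align*}
The last step uses that the inner sum is a positive definite integral form in the $m_i$. If $E$ is not stable, the hypothesis gives $2p_i\leq\langle y_i,x\rangle$. Hence $\sum p_\alpha\leq\sum m_ip_i\leq x^2/2$, as required.
\end{proof}

From here through Section \ref{span}, $v$ and $w$ satisfy \eqref{orth} and $\sigma$ is admissible. We rotate $\sigma$ so that $\phi=0$, and we work in the heart $\mathcal A=\cP[0,1)$. The subcategory $\cP(0)$ is closed under subobjects and quotients in $\mathcal A$. By Serre duality,
\begin{equation}\label{amp}
\Ext^i(E,G)=0\quad\text{for } i\neq0,1,\quad E\in\cP(0),\quad G\in\cP(0,1).
\end{equation}

By \eqref{adm}, Lemma \ref{dense} applies to the class $v+w$ with $I=(0,\psi)$. It also applies to $\M_v$. Indeed, if $Z(y)$ lies strictly between $0$ and $Z(v)$, adding the inequalities \eqref{adm} for $y$ and for $v-y$ gives $\langle y,v-y\rangle\geq2$. Likewise, it applies to $\M_w$.

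\subsection{The theta locus}

Consider an exact sequence $0\to G_1\to G\to G_2\to0$ in $\mathcal A$. Its first order deformations form the space $H^1(C)$, where the complex $C$ of filtered endomorphisms sits in two triangles
\begin{equation}\label{filt}
\begin{gathered}
C\to\RHom(G,G)\to\RHom(G_1,G_2),\\
\RHom(G_2,G_1)\to C\to\RHom(G_1,G_1)\oplus\RHom(G_2,G_2).
\end{gathered}
\end{equation}

\begin{proposition}\label{divisor}
The section $\theta$ does not vanish identically on any component of $\M_v\times\M_w$.
\end{proposition}

\begin{proof}
Suppose that it does. On some nonempty open subset of $\m_v\times\m_w$, the number $h=\dim\Hom(E,F)=\dim\Ext^1(F,E)$ is then constant and positive. Put $u=v+w$. Over this subset, the nonsplit sequences
$$0\to E\to G\to F\to0$$
are parametrized by a $\mathbb P^{h-1}$-bundle. This is a smooth space of dimension $u^2+3+h$, with tangent space $H^1(C)$.

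Let $g=\dim\Hom(G,G)$. The second triangle in \eqref{filt} gives $H^0(C)=k$. By the first, $H^1(C)\to\Ext^1(G,G)$ has a kernel of dimension $h-g+1$, and so has rank $u^2+2+g$. The miniversal deformation space of $G$ therefore contains a smooth germ of dimension $u^2+2+g$.

On the other hand, $G\in\cP(0,\psi)$, because a stable subobject of phase $\psi$ or a stable quotient of phase $0$ would split the sequence. By Lemma \ref{dense}, the miniversal deformation space has dimension $u^2+1+g$. This is a contradiction.
\end{proof}

\subsection{Subobjects of a general stable object}

Generic smoothness is not available in characteristic $p$. The next estimate takes its place.

\begin{lemma}\label{pairs}
Let $u=x+y$. The pairs $(G_1,G)\in\m_x\times\m_u$ for which there is an injection $G_1\to G$ in $\mathcal A$ with stable cokernel form a constructible set of dimension at most
$$\dim\m_u+1-\langle x,y\rangle.$$
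\end{lemma}

\begin{proof}
Let $G_2$ be the cokernel and let $h=\dim\Hom(G_1,G)$. By \eqref{filt}, the cohomology of $C$ lies in degrees $0,1,2$, with $h^0(C)=1$ and $\chi(C)=-u^2+\langle x,y\rangle$. Moreover $h^2(C)-2$ is at most the dimension of the cokernel of
$$\Ext^1(G_1,G_1)\to\Ext^2(G_2,G_1).$$
This cokernel is dual to the kernel of $\Hom(G_1,G_2)\to\Ext^1(G_1,G_1)$, which has dimension $h-1$. Hence
$$h^1(C)\leq u^2+3-\langle x,y\rangle+(h-1).$$
This bounds the dimension of the space of sequences with the given value of $h$. That space maps to $\m_x\times\m_u$ with fibers which are open in $\mathbb P^{h-1}$. The lemma follows.
\end{proof}

\begin{proposition}\label{goodG}
Let $u\in\Lambda$ have $u^2>0$ and $\operatorname{Im}Z(u)>0$, and let $\triangle$ be the closed triangle with vertices $0,Z(v),Z(u)$. Assume that $\langle x,u-x\rangle\geq2$ whenever $x\neq v$, $Z(x)\in\triangle$, and both $x$ and $u-x$ are classes of nonzero semistable objects of $\mathcal A$. Then there is a stable $G\in\mathcal A$ of class $u$ with the following properties.
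\begin{itemize}
\item[(i)] Let $E\in\cP(0)$ with $Z(E)\leq Z(v)$, and let $\beta:E\to G$ be nonzero. Then $E$ is stable of class $v$, and $\beta$ is injective with stable cokernel.
\item[(ii)] These objects $E$ form a subset of $\m_v$ of dimension at most $1-\langle v,u-v\rangle$. The subset is empty if this number is negative.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemmas \ref{nonempty} and \ref{dense}, $\m_u$ is nonempty. Only finitely many classes $x$ of stable objects have $Z(x)\in\triangle$. Apply Lemma \ref{pairs} to each of them, and take $G\in\m_u$ general. Then every stable $G_1\subset G$ with stable quotient and with $Z(G_1)\in\triangle$ has class $v$, and these $G_1$ obey the bound in (ii).

Normalize so that $Z(v)=1$ and $Z(u)=1+\sqrt{-1}$, and put $d=\operatorname{Re}Z-\operatorname{Im}Z$. Consider all subobjects $0\neq G_1\subsetneq G$ with $\operatorname{Re}Z(G_1)\leq1$. Their stable factors have phases in $[0,\frac14)$. Hence $Z(G_1)\in\triangle$, and by (S1) the number $d(G_1)\in(0,1]$ takes finitely many values. We claim that if $d(G_1)$ is minimal, then $G_1$ and $G_2=G/G_1$ are stable.

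If $G_1$ is not stable, let $G_1'$ be a stable subobject of maximal phase. The factors of $G_1/G_1'$ have phases in $[0,\frac14)$. So both $\operatorname{Re}Z$ and $d$ are smaller on $G_1'$ than on $G_1$, contradicting minimality.

If $G_2$ is not stable, let $G_2'$ be a stable quotient of minimal phase, and let $G_1'$ be the kernel of $G\to G_2'$. The phase of $G_2'$ is at most that of $G_2$, hence at most $\frac12$. Thus $\operatorname{Re}Z(G_1')\leq1$. The factors of $G_1'/G_1$ are factors of $G_2$, and have phases in $(\frac14,1)$. Thus $d(G_1')<d(G_1)$, again a contradiction.

By the choice of $G$, a minimizing $G_1$ has class $v$, so the minimum of $d$ is $1$. Therefore all the subobjects under consideration are minimizing. For $\beta$ as in (i), the image of $\beta$ is one of them. It is thus stable of class $v$ with stable quotient, and $Z(E)\leq Z(v)$ forces $\ker\beta=0$.
\end{proof}

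\subsection{A proper cover of the moduli stack}

We call a map $f:P\to E$, with $E\in\cP(0)$, a \emph{framing} if it factors through no proper subobject of $E$ in $\cP(0)$.

\begin{lemma}\label{frame}
There is a semistable object $P$, of phase in $(-1,0)$, such that for each $E\in\M_v$ the complex $\RHom(P,E)$ is concentrated in degree $0$ and contains a framing.
\end{lemma}

\begin{proof}
Acting by $\widetilde{GL}{}_2^+(\mathbb R)$ and keeping $\phi=0$, we arrange that $Z$ is an isometry on $(\ker Z)^\perp$. Writing $x_-$ for the component of $x$ in $\ker Z$, we have
$$\langle x,y\rangle=Z(x)\cdot Z(y)-x_-\cdot y_-,$$
where the dots are Euclidean products. For $t\gg0$, choose $u\in\Lambda$ within a bounded distance of the vector of $(\ker Z)^\perp$ with central charge $t(1+\sqrt{-1})$. Then $u^2>0$.

Suppose $u=x+y$, where $x,y$ are classes of nonzero semistable objects of $\mathcal A$ and $Z(x)\in\triangle$. Both phases lie in $[0,\frac13]$, so
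$$\langle x,y\rangle\geq\tfrac12|Z(x)|\,|Z(y)|-\tfrac14|u_-|^2.$$
One of the two masses is at least $|Z(u)|/2$, and the other is bounded below by (S1). The right side therefore tends to infinity with $t$. For large $t$ we also have $\langle v,u-v\rangle\geq2$, and $\langle y,u\rangle>0$ for the finitely many classes $y$ of stable factors of objects of $\M_v$.

Proposition \ref{goodG} now gives a stable $G'$ of class $u$ which receives no nonzero map from any such factor $S$. By \eqref{amp} and Serre duality, $\RHom(G'[-1],S)$ is concentrated in degree $0$, and it is nonzero. Hence $\Hom(G'[-1],\cdot)$ is exact and faithful on the subquotients of objects of $\M_v$. Take $P=G'[-1]^{\oplus\langle v,u\rangle}$. The evaluation map is a framing.
\end{proof}

Let $\mathcal W=\RHom(P,\cE)$, a vector bundle on $\M_v$, and let $\rho$ be its rank. Let $\Quot$ be the space of framed objects $(E,f)$ with $E\in\M_v$.

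The framings are the surjections $P\to E$ in the heart $\cP(-1,0]$. For small $\varepsilon>0$, they are also exactly the quotients of $P$ of class $v$ in $\cP(-1+\varepsilon,\varepsilon]$. Indeed, the kernels of the former and the targets of the latter have bounded mass, so by (S1) their stable factors have only finitely many possible phases. By (S3), $\Quot$ is a universally closed algebraic space of finite type.

Let $(E_0,f_0)$ and $(E,f)$ be framed objects, and let $(\alpha,c)\in\Hom(E_0,E)\oplus k$ be nonzero. Surjectivity of $f_0$ and $f$ shows that
\begin{equation}\label{schur}
\alpha f_0=cf\quad\Longrightarrow\quad c\neq0\text{ and $\alpha$ is an isomorphism.}
\end{equation}
The diagonal of $\Quot$ is thus the projectivized space of solutions of $\alpha f_0=cf$, and so it is a proper map. Hence $\Quot$ is \emph{proper}.

The space $\Quot$ is open in $\Tot(\mathcal W)$. So $\Quot\to\M_v$ is smooth, and it is surjective by Lemma \ref{frame}. In particular $\Quot$ is reduced. Over the stable locus, it is a $\mathbb P^{\rho-1}$-bundle over $\m_v$ in the \'etale topology.

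\section{The theta isomorphism}

\subsection{The pole of a theta section}

We first examine $\theta(K)$ near the points where $K$ acquires cohomology in degree $-1$.

\begin{lemma}\label{pole}
Let $B$ be a classical algebraic space of finite type, and let $Y\to B$ be a quasi-smooth derived algebraic space. Let $K$ be a perfect complex on $Y$ of rank $0$ and amplitude $[-1,1]$. Suppose that $\Gamma=\mathbb P(K[-1])$ maps isomorphically to $B$. Then $\iota:\Gamma\to Y$ is a closed immersion, and $\iota^!(\det K^{-1})[1]$ is a line bundle on $\Gamma$. The section $\theta(K)$, defined on $Y\setminus\Gamma$, has a boundary
$$\partial\theta(K)\in H^1_\Gamma(Y,\det K^{-1})$$
which is the image of a nowhere vanishing section of this line bundle.
\end{lemma}

\begin{proof}
The fiber of $\iota$ over $y$ is $\mathbb P(H^{-1}(K_y))$, so $\dim H^{-1}(K_y)\leq1$. Near a point of the image of $\Gamma$, we may therefore present $K$ as
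$$\cO\xrightarrow{\ x\ }\cO^{n}\xrightarrow{\ M\ }\cO^{n-1},$$
together with a null-homotopy of $Mx$. Let $\mathbb M$ be the space of $(n-1)\times n$ matrices. The presentation is a map from $Y$ to the complete intersection
$$\mathcal Y=\{(x,M):Mx=0\}\subset\mathbb A^n\times\mathbb M,$$
and $\Gamma$ is the derived preimage of $0\times\mathbb M\subset\mathcal Y$. In particular, $\iota$ is a closed immersion.

We compute first on $\mathcal Y$. Let $\mathcal H=H^n_{x=0}(\cO_{\mathbb A^n\times\mathbb M})$, a free $\cO_{\mathbb M}$-module. The local cohomology of $\cO_{\mathcal Y}$ along $x=0$ is computed by the Koszul complex of the $n-1$ entries of $Mx$ on $\mathcal H[-n]$. It vanishes in degrees below $1$, and in degree $1$ it is a submodule of $\mathcal H$. We claim that
\begin{equation}\label{fraction}
\partial\theta=\pm\left[\frac1{x_1\cdots x_n}\right]\in\mathcal H.
\end{equation}
It suffices to check this over a dense open subset of $\mathbb M$. There we can bring $M$ to the form $(0\,|\,\mathrm{Id})$ by a change of the coordinates $x$ lying in $SL_n(\cO_{\mathbb M})$. Such a change preserves the right side of \eqref{fraction}. Now $\mathcal Y$ is given by $x_2=\dots=x_n=0$, and $\theta=\pm1/x_1$. This proves the claim.

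Return to $Y$. The classical zero locus of $x$ is a section of $Y\to B$, so $x:Y\to\mathbb A^n_B$ is unramified along $\Gamma$. \'Etale locally, it factors through a closed immersion $Y\to W$ with $W$ \'etale over $\mathbb A^n_B$. Lift the entries of $M$ to $W$, and let $Y'\subset W$ be the derived zero locus of $Mx$. We obtain maps $Y\to Y'\to\mathcal Y$.

The derived preimage of $0\times\mathbb M$ in $Y'$ is $\{x=0\}\subset W$, and its derived preimage in $Y$ is $\Gamma$. Both are \'etale over $B$. So the cotangent complex of $Y\to Y'$ vanishes along $\Gamma$, the map is \'etale there, and we may replace $Y$ by $Y'$.

Since $x$ is a regular sequence on $W$, the Koszul description and \eqref{fraction} pull back to $Y'$. Thus the sheaves $\mathcal H^j_\Gamma(\cO_{Y'})$ vanish for $j<1$, and $\mathcal H^1_\Gamma(\cO_{Y'})\subset\mathcal H^n_\Gamma(\cO_W)$. By the self-duality of the Koszul complex,
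$$\iota^!\cO_{Y'}[1]=\mathcal Ext^n_W(\cO_\Gamma,\cO_W).$$
This is a line bundle on $\Gamma$, and it embeds in $\mathcal H^n_\Gamma(\cO_W)$ as the submodule generated by the fraction \eqref{fraction}. The lemma therefore holds locally. The local sections are unique, so they glue. Finally, $H^1_\Gamma=H^0(\mathcal H^1_\Gamma)$ by the vanishing in lower degrees, so the equality holds globally.
\end{proof}

\subsection{The residue formula}\label{setup}

Let $N$ be a connected component of $\Quot$; we will soon see that there is only one. Let $\bN$ be the corresponding open subspace of $\Tot(\mathcal W)$ over the derived enhancement of $\M_v$. By Lemma \ref{dense}, $N$ is the derived fiber of $\delta:\bN\to\bS$. Hence there is a triangle
\begin{equation}\label{sqzero}
\cO_N[1]\to\cO_{\bN}\to\cO_N.
\end{equation}

Fix a stable object $G$ such that
\begin{equation}\label{hypG}
\langle v,v(G)\rangle=v^2,\qquad \Ext^i(E,G)=0\ \text{ for } i\neq0,1\text{ and all }(E,f)\in N.
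\end{equation}
The line bundle $\det\RHom(\cE,F)^{-1}$ on $\M_v$ depends only on $v(F)$, and we denote it by $\Theta_{v(F)}$. Indeed, the kernel of $K(X)\to\Lambda$ is generated by differences of points, and the restriction of $\det\cE$ to $\M_v\times\{p\}$ is independent of $p\in X$ because $H^1(\cO_X)=0$. Let $L$ be the pullback of $\Theta_{v(G)-v}$ to $N$.

As $\delta$ is smooth at $G$, there is a deformation of $G$ over $\bS$ whose determinant map is the identity of $\bS$. Let $\cG$ be its pullback under $\delta:\bN\to\bS$. By construction,
\begin{equation}\label{samedet}
\delta(\cG)=\delta(\cE).
\end{equation}
Define derived spaces over $\bN$ by
$$\bT=\Tot\big(\RHom(\cE,\cG)\oplus\cO^{\rho-1}[-1]\big),\qquad \mathbf Q=\mathbb P(\RHom(\cE,\cG)).$$
We write $(\beta,\eta)$ for the tautological section on $\bT$. The second summand compensates for the choice of framing. The space $\bT$ is quasi-smooth, of virtual dimension
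$$(v^2+\rho)-v^2-(\rho-1)=1.$$
Its dualizing complex is thus $\omega[1]$ for a line bundle $\omega$. Being equivariant for the scaling action on the cone $\bT$, the bundle $\omega$ is pulled back from $\bN$.

Let $\bT^\circ\subset\bT$ be the open subspace where $\beta\neq0$. Its projection to $\bN$ factors through $\mathbf Q$. Its complement is the zero section, whose underlying space $N$ is proper. Grothendieck duality \cite[Ch.~6]{Lu} on the projective completion $\overline{\bT}$ defines the residue map
$$\Res:\ R\Gamma(\bT^\circ,\omega)\xrightarrow{\ \partial\ }R\Gamma_N(\bT,\omega)[1]\to R\Gamma(\overline{\bT},\omega)[1]\to k.$$

Let $B$ be a second copy of the classical space $N$, with universal framed object $(\cE_0,f_0)$. On $B\times\bT$, form the complexes
\begin{align*}
A&=\Fib\big(\RHom(\cE_0,\cE)\oplus\cO\to\mathcal W\big),&(\alpha,c)&\mapsto\alpha f_0-cf,\\
K&=\Cone\big(A\to\RHom(\cE_0,\cG)\oplus\cO^{\rho-1}[-1]\big),&(\alpha,c)&\mapsto(\beta\alpha,c\eta).
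\end{align*}
Here $A$ has amplitude $[0,2]$ and rank $1-\rho-v^2$. So $K$ has amplitude $[-1,1]$ and rank $0$.

We check the hypothesis of Lemma \ref{pole}. A point of $\Gamma=\mathbb P(K[-1])$ over a derived test scheme consists of:
\begin{itemize}
\item points $(E_0,f_0)$ of $B$ and $(E,f,\beta,\eta)$ of $\bT$;
\item a nowhere vanishing pair $(\alpha,c)$, up to scale, with a homotopy $\alpha f_0\simeq cf$;
\item null-homotopies of $\beta\alpha$ and $c\eta$.
\end{itemize}
By \eqref{schur}, $c$ and $\alpha$ are invertible, and we scale so that $c=1$. The second item is then an identification of $(E,f)$ with $(E_0,f_0)$. The third is an identification of $(\beta,\eta)$ with zero. Hence $\Gamma\to B$ is an isomorphism, and $\Gamma$ is the diagonal $\Delta\subset B\times N$, placed in the zero section. In particular, $\theta(K)$ is defined on $B\times\bT^\circ$.

The line bundle
\begin{equation}\label{detK}
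\det K=\det\RHom(\cE_0,\cG)\otimes\det\RHom(\cE_0,\cE)^{-1}\otimes\det\mathcal W
\end{equation}
comes from $B\times\bN$. On $B\times\bN$ we may therefore set
$$\cL=(L\boxtimes\omega)\otimes\det K.$$

\begin{proposition}\label{cauchy}
There is an isomorphism $\cL|_{B\times N}\cong\cO\boxtimes L$ with the following property. For every \'etale map of finite type $U\to B$ and every class $s\in H^i(U\times\bN,\cL)$,
\begin{equation}\label{res}
s|_\Delta=\Res\big(s|_{U\times\bT^\circ}\cdot\theta(K)\big)\quad\text{in } H^i(U,L).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{detK}, $\cL$ is trivial on each slice $B\times\{\text{point}\}$. Since $B$ and $N$ are proper, connected and reduced, the seesaw lemma gives $\cL|_{B\times N}=\cO\boxtimes L'$, where $L'=\cL|_\Delta$.

The map $\iota:\Gamma\to B\times\bT$ is a section of the projection to $B$, so $\iota^!(L\boxtimes\omega)[1]=L$. By Lemma \ref{pole}, multiplication by $\partial\theta(K)$ is restriction to $\Gamma$, followed by an isomorphism
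$$L'\cong\iota^!(L\boxtimes\omega)[1]=L$$
and by the Gysin map of $\iota$. The Gysin map of a section, composed with the trace map of the projection, is the identity. Finally, the boundary of $s\cdot\theta(K)$ along $U\times N$ is the image of its boundary along $\Gamma$. This gives \eqref{res}.
\end{proof}

\subsection{Vanishing of cohomology}

To use \eqref{res}, we must extend classes from $B\times N$ to $B\times\bN$. Let $\widetilde L$ be the restriction of $\cL$ to a slice $\{\text{point}\}\times\bN$. Then $\cL=\cL_0\otimes\widetilde L$, with $\cL_0$ trivialized on $B\times N$. By \eqref{sqzero}, the obstruction to extending this trivialization is a class $\kappa\in H^2(B\times N,\cO)$.

\begin{lemma}\label{extend}
The K\"unneth component of $\kappa$ in $H^2(B,\cO)\otimes H^0(N,\cO)$ vanishes.

Consequently, let $\widetilde J$ be a quasi-coherent complex on $\bN$ whose restriction $J$ to $N$ satisfies $H^j(N,J)=0$ for $j>i$. Then for each $s\in H^i(N,J)$, the class $1\otimes s$ extends to $H^i(B\times\bN,\cL_0\otimes\widetilde J)$.
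\end{lemma}

\begin{proof}
Choose $(E,f)\in N$ with $E$ stable, and a section $\bS\to\bN$ of $\delta$ through this point. Along the section, $\cE$ and $\cG$ are deformations over $\bS$. They are classified by elements
$$\gamma_E\in\Ext^2(E,E),\qquad\gamma_G\in\Ext^2(G,G),$$
whose traces are equal by \eqref{samedet}. Let $\Phi=\RHom(\cE_0,\cdot)$, a functor from perfect complexes on $X$ to perfect complexes on $B$. By \eqref{detK}, the component in question is, up to sign,
$$\tr\Phi(\gamma_G)-\tr\Phi(\gamma_E)\in H^2(B,\cO).$$
We have $\dim\Ext^1(E,G)\geq v^2>0$. By Serre duality we can write $\gamma_E=\xi'\xi$, with $\xi\in\Ext^1(E,G)$ and $\xi'\in\Ext^1(G,E)$. Comparing traces gives $\gamma_G=-\xi\xi'$. The graded symmetry of the trace on $B$ now shows that the displayed difference is zero.

For the second statement, $s$ extends to a class of $\widetilde J$ because $H^{i+2}(N,J)=0$. By naturality of the connecting map of \eqref{sqzero}, the obstruction to extending $1\otimes s$ is then $\kappa\cup s$. This vanishes, since every K\"unneth component of $\kappa$ has positive degree along $N$.
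\end{proof}

Let $Q=\mathbf Q\times_{\bN}N$, and write $q$ for the projections of $\mathbf Q$ and $Q$.

\begin{proposition}\label{vanish}
If $H^j(Q,L)=0$ for all $j\geq i$, then $H^j(N,L)=0$ for all $j\geq i$.
\end{proposition}

\begin{proof}
By descending induction, we may assume that $H^j(N,L)=0$ for $j>i$. Let
$$\widetilde J=\Fib(\widetilde L\to q_*q^*\widetilde L).$$
Its restriction $J$ to $N$ has no cohomology above degree $i$, and $H^i(N,J)\to H^i(N,L)$ is onto. Let $s\in H^i(N,L)$. By Lemma \ref{extend}, $1\otimes s$ extends to a class of $\cL$ which vanishes on $B\times\mathbf Q$, and hence on $B\times\bT^\circ$. Formula \eqref{res} gives $s=0$.
\end{proof}

\begin{corollary}\label{conn}
The space $\Quot$ is connected. On $\M_v\times\M_w$ there is an isomorphism
$$\det\RHom(\cE,\cF)^{-1}\cong\Theta_w\boxtimes\Theta_v,$$
where $\Theta_v=\det\RHom(E,\cF)^{-1}$ for any $E$ of class $v$.
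\end{corollary}

\begin{proof}
Suppose that there is a component other than $N$, and let $G$ be a stable object underlying one of its points. The framings of $G$ form a connected set, so $G$ does not occur in $N$. Hence $\Hom(E,G)=\Hom(G,E)=0$ for all $(E,f)\in N$. Then \eqref{hypG} holds, $L=\cO$, and $Q$ is empty. Proposition \ref{vanish} gives $H^0(N,\cO)=0$, which is absurd.

The ratio of the two line bundles is trivial on all slices, in both directions. As $\M_w$ is reduced, the seesaw lemma trivializes it on $N\times\M_w$. On each slice $N\times\{F\}$ a trivialization is unique up to a scalar, so it comes from $\M_v$. The descent condition for the smooth cover $N\times\M_w\to\M_v\times\M_w$ thus holds at all closed points. By reducedness, it holds.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}\label{span}

The stacks are nonempty by Lemma \ref{nonempty}, and $\Theta$ is a divisor by Proposition \ref{divisor}.

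By \eqref{adm}, Proposition \ref{goodG} applies to $u=v+w$. Let $G$ be the resulting object. It satisfies \eqref{hypG} by \eqref{amp}, and $L$ is the pullback of $\Theta_w$. Write $V^i=H^i(N,L)$, and let $V'\subset V^0$ be the span of the sections $\theta_F$ for $F\in\M_w$.

\vskip.1in
\emph{Step 1: $V^i=0$ for $i\geq2$.} Locally on $N$, the space $Q$ is the derived zero locus in $\mathbb P^{m-1}_N$ of a collection of linear forms. In the Koszul complex, $\cO(-j)$ sits in degree $-j$. It has higher cohomology only in degree $m-1$, and only for $j\geq m$. Hence $q_*\cO_Q$ has no cohomology sheaves in positive degrees.

By Proposition \ref{goodG}, this complex is supported over the stable locus. There it is pulled back, along a projective bundle, from a complex on $\m_v$ whose support has dimension at most $1$. So $H^j(Q,L)=0$ for $j\geq2$, and Proposition \ref{vanish} applies.

\vskip.1in
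\emph{Step 2: expansion of $\theta(K)$.} On $\bT^\circ$, let $\cF=\Cone(\beta:\cE\to\cG)$. By Proposition \ref{goodG}, this is a family of stable objects of class $w$. By \eqref{samedet}, $\delta(\cF)=0$. Lemma \ref{dense} then shows that $\cF$ is classified by a map from $\bT^\circ$ to the \emph{classical, reduced} stack $\M_w$.

On $B\times\M_w$, write $\theta=\sum\theta_j\otimes t_j'$ with $\theta_j\in V^0$ and with linearly independent $t_j'\in H^0(\M_w,\Theta_v)$. Since $\M_w$ is reduced, the $\theta_j$ lie in $V'$.

On $B\times\bT^\circ$, there is a projection $K\to\RHom(\cE_0,\cF)$. Its fiber $K'$ is an extension of the vector bundle $\mathcal W/\cO f$ by $\cO^{\rho-1}[-1]$. So $K'$ has amplitude $[0,1]$ and rank $0$, and
\begin{equation}\label{expand}
\theta(K)=\theta(K')\cdot\theta\big(\RHom(\cE_0,\cF)\big)=\sum_j\theta_j\,t_j,
\end{equation}
where $t_j=\theta(K')\,t_j'$ is a section of $\cL^{-1}\otimes\omega$ over $B\times\bT^\circ$.

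\vskip.1in
\emph{Step 3: $V^0=V'$.} Let $\mathcal V$ be the zeroth direct image sheaf of $\cL$ under $B\times\bN\to B$. By \eqref{sqzero} and the vanishing of $V^2$, there is an exact sequence
$$V^1\otimes\cO_B\to\mathcal V\xrightarrow{\ \pi\ }V^0\otimes\cO_B\to0.$$
Define
$$\tau:\mathcal V\to V'\otimes\cO_B,\qquad\tau(s)=\sum_j\theta_j\otimes\Res(s\,t_j).$$
Let $\mathrm{ev}:V^0\otimes\cO_B\to L$ be the evaluation map. Formulas \eqref{res} and \eqref{expand} say that
$$\mathrm{ev}\circ\tau=\mathrm{ev}\circ\pi.$$

Since $H^0(B,\cO)=k$, maps between trivial bundles on $B$ are constant. The constant map $V^1\to V'$ induced by $\tau$ is killed by $\mathrm{ev}$, so it is zero. Hence $\tau$ descends to a constant map $\bar\tau:V^0\to V'$ with $\mathrm{ev}\circ\bar\tau=\mathrm{ev}$. In other words, $s=\bar\tau(s)\in V'$ for every $s\in V^0$.

As $N\to\M_v$ is a smooth cover, $H^0(\M_v,\Theta_w)$ injects into $V^0$. So this space is finite dimensional and is spanned by the $\theta_F$.

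\vskip.1in
\emph{Step 4: symmetry.} The parallelogram of the pair $(w,-v)$ is $\Pi-Z(v)$, and
$$\langle x-v,\,w-x\rangle=\langle x,\,v+w-x\rangle.$$
So $\sigma$ is also admissible for $(w,-v)$, with phases $\psi<1$. By Serre duality, $\RHom(F,E[1])$ is the transpose of the two-term complex $\RHom(E,F)$, and has the same theta section. Hence the sections $\theta(E,\cdot)$ span $H^0(\M_w,\Theta_v)$. Both stacks have only constant functions, so the isomorphism of Corollary \ref{conn}, and with it $\mathsf D$, is unique up to a scalar. We have shown that $\mathsf D$ and its transpose are surjective. Therefore $\mathsf D$ is an isomorphism.

\vskip.1in
Finally, suppose that all objects of $\M_v$ are stable. Then $N\to\m_v$ is a projective bundle, so $H^i(\m_v,\Theta_w)=V^i$, which vanishes for $i\geq2$. For $s\in V^1$, Lemma \ref{extend} extends $1\otimes s$ to a class $\tilde s$ of $\cL$. By \eqref{res} and \eqref{expand},
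$$s=\sum_j\theta_j\Res(\tilde s\,t_j),\qquad\Res(\tilde s\,t_j)\in H^1(B,\cO)=H^1(\m_v,\cO).$$
If the last group vanishes, so does $V^1$. \qed

\subsection{Proof of Theorem \ref{complexes}}\label{near}

Put $u=v+w$. Let $Z$ vary in a compact set of central charges with negative definite kernel. The condition $Z(x)\in\Pi$ bounds $|Z(x)|$, and so gives $x^2\leq c-c'\|x\|^2$ for fixed positive constants $c,c'$. Hence only finitely many $x$ can violate \eqref{adm} for some $Z$ in the set. Since $Z(x)\notin\Pi$ is an open condition on $Z$, it suffices to verify \eqref{adm} for $Z_0$.

Let $Z_0(x)\in\Pi$, and write $x=av+bw+n$ with $a,b\in[0,1]$ and $n\perp v,w$. Then $av^2$ and $bw^2$ are integers, and
$$\langle x,u-x\rangle=a(1-a)v^2+b(1-b)w^2-n^2$$
is a sum of three nonnegative terms. Suppose that it is at most $1$.

If $a,b\in\{0,1\}$, then $n\in\Lambda$ has even square. So $n=0$ and $x\in\{0,v,w,u\}$.

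If $a,b\in(0,1)$, each of the first two terms is at least $\frac12$. Equality forces $v^2=w^2=2$ and $x=u/2$. But then $x^2=1$, which is impossible.

In the remaining case, exchanging $v$ with $w$ and $x$ with $u-x$ if necessary, we have $0<a<1$ and $b=0$. Then $y=v-x$ satisfies $\langle x,y\rangle=1$, and
$$x^2=av^2-1\geq0,\qquad y^2=(1-a)v^2-1\geq0.$$
Both vectors lie in the hyperbolic lattice $w^\perp$, so $x^2y^2\leq1$. As the squares are even, one of the two vectors is isotropic. It pairs to $1$ with $v$ and to $0$ with $w$, so $(v,w)$ is of Hilbert--Chow type.

This case is excluded. Thus \eqref{adm} holds, and Theorem \ref{criterion} applies. \qed

\section{Generic strange duality}

We return to the sheaves and the notation of Theorem \ref{sheaves}.

\subsection{Sheaves of minimal degree}\label{mindeg}

By assumption, $\deg=c_1\cdot H/H^2$ takes integer values. In particular, semistable sheaves of degree $1$ are slope stable.

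Let $\mathcal B$ be the tilt of $\operatorname{Coh}X$ at slope $0$. Its objects $F$ have cohomology in degrees $-1$ and $0$; the sheaf $\mathcal H^{-1}(F)$ is torsion free with all slopes nonpositive, and the torsion free part of $\mathcal H^0(F)$ has all slopes positive. For rational $\lambda>1$, the central charge
$$Z_\lambda(x)=\lambda x_0-x_4+\sqrt{-1}\,\deg x$$
defines a stability condition $\sigma_\lambda\in\Stab^\dagger(X)$ with heart $\mathcal B$ \cite{Br}, \cite{MYY}. The following comparison is well known.

\begin{lemma}\label{gieseker}
The $\sigma_\lambda$-semistable objects of $\mathcal B$ of class $w$ are the sheaves in $\m_w$. Those of class $-v^\vee$ are the shifted derived duals $E^\vee[1]$ with $E\in\m_v$. All of them are stable.
\end{lemma}

\begin{proof}
An object $F\in\mathcal B$ of degree $1$ is semistable exactly when it receives no nonzero map from an object of $\mathcal B$ of degree $0$, and it is then stable. The objects of degree $0$ are generated under extensions by the skyscrapers $\cO_p$ and the shifts $V[1]$ of slope semistable bundles of degree $0$. These do not map to a torsion free sheaf. By duality, they do not map to $E^\vee[1]$ either, since $\Hom(E,\cO_p[-1])=\Hom(E,V^\vee)=0$.

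Conversely, let $F$ be semistable of degree $1$. If its rank is positive, the torsion free part of $\mathcal H^0(F)$ has degree at least $1$. Then $\mathcal H^{-1}(F)$ and the torsion of $\mathcal H^0(F)$ have degree $0$, and must vanish. So $F$ is a torsion free sheaf whose torsion free quotients have positive degree, and it is slope stable.

If the rank is negative, then $\mathcal H^{-1}(F)$ is nonzero and has no subsheaf of degree $0$. It is therefore slope stable of degree $-1$, and $\mathcal H^0(F)$ has finite length. The complex $E=F^\vee[1]$ satisfies
$$\Hom(E,\cO_p[i])=\Hom(\cO_p,F[i+1])=0\quad\text{for } i\neq0,1,$$
and it is a vector bundle away from finitely many points. Hence $E$ is a torsion free sheaf. Its dual is $\mathcal H^{-1}(F)$, so it is slope stable.
\end{proof}

Let $R=\rk v+\rk w\geq2$ and $R'=R-\chi(v)-\chi(w)$. Then $R'\geq R$ by (ii), and
$$w+v^\vee=(R,0,-R').$$
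Put $\lambda_0=R'/R\geq1$.

\begin{lemma}\label{admsheaf}
For $\lambda>\lambda_0$ sufficiently close to $\lambda_0$, the stability condition $\sigma_\lambda$ is admissible for $(w,-v^\vee)$.
\end{lemma}

\begin{proof}
Both vectors have degree $1$, and $\operatorname{Re}Z_\lambda(w+v^\vee)=\lambda R+R'>0$. So the phases are in the required order. Put $u=w-v^\vee$. As in Section \ref{near}, only finitely many classes $x$ can violate \eqref{adm} for $\lambda$ near $\lambda_0$, and we exclude them one at a time. Replacing $x$ by $u-x$, we may assume that its degree is $0$ or $1$.

Suppose $x=(i,D,j)\neq0$ with $D\cdot H=0$. Then $Z_\lambda(x)\in\Pi$ means $j=\lambda i$. If $(i,j)\neq(0,0)$, this holds for at most one $\lambda$. If $(i,j)=(0,0)$, then $\langle x,u-x\rangle=-D^2\geq2$.

Suppose $x=w+(i,D,j)\neq w$ with $D\cdot H=0$. By openness, it is enough to treat $\lambda=\lambda_0$. The condition $Z_{\lambda_0}(x)\in\Pi$ reads $0\leq Rj-R'i\leq2RR'$. Using the symmetry $x\mapsto u-x$ again, we may assume that
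$$0\leq Rj-R'i\leq RR'.$$
We compute
$$\langle x,u-x\rangle=(Rj-R'i)+2ij-D^2.$$
If $ij\geq0$, the three terms are nonnegative. If moreover $ij>0$, the second is at least $2$. If exactly one of $i,j$ is nonzero, the first is at least $2$. If $i=j=0$, the third is at least $2$.

If $ij<0$, then $i<0<j$ and $Rj+R'|i|\leq RR'$. Hence $|i|<R$ and $j<R'$, and
$$\langle x,u-x\rangle\geq j(R-|i|)+|i|(R'-j)\geq2.\qedhere$$
\end{proof}

By Serre duality, $\RHom(F,E^\vee[1])$ is the transpose of $R\Gamma(E\otimes^{\mathbf L}F)$, so the two theta sections agree. Apply Theorem \ref{criterion} to $(w,-v^\vee)$ and, as in Step 4 of its proof, to $(-v^\vee,-w)$. We find that $\Theta$ is a divisor and $\mathsf D$ is an isomorphism, and that $\Theta_w$ and $\Theta_v$ have no cohomology in degrees $\geq2$.

In characteristic zero, $\m_v$ and $\m_w$ are irreducible symplectic varieties \cite{Y}. So $H^1(\cO)=0$, and the first cohomology groups of the theta bundles vanish too. Their Euler characteristics equal $\binom{a+b}{a}$ by \cite{OG}; see \cite[\S3]{MO2}. This proves Theorem \ref{sheaves} in characteristic zero. In characteristic $p$, it remains to treat $H^1$ and the dimension formula.

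\subsection{Mixed characteristic}

The moduli stack of primitively polarized $K3$ surfaces is flat over $\mathbb Z$ \cite{De}. Its generic fiber is smooth, so it is reduced. Let $S$ be an \'etale chart, and let $t$ be a geometric point of $S$ satisfying the hypothesis of Theorem \ref{sheaves}. We freely replace $S$ by an \'etale neighborhood of $t$.

The relative moduli spaces $\m[v]$ and $\m[w]$ are projective over $S$ \cite{La}. We write $\pi$ for either projection. Near $t$ they contain only stable sheaves, and $R\Gamma(E\otimes^{\mathbf L}F)$ has amplitude $[0,1]$. They are smooth over $S$, because the determinant $H$ extends and the trace on $\Ext^2$ is injective \cite{LO}.

We may therefore choose sheaves of types $v$ and $w$ over $S$, and use them to define the relative bundles $\Theta_v$ and $\Theta_w$. The argument of Section \ref{setup} and the seesaw lemma show that, after shrinking $S$, $\theta$ is a section of $\Theta_w\boxtimes\Theta_v$ on $\m[v]\times_S\m[w]$.

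By flat base change along $\m[w]\to S$, every section $\theta_F$ on the fiber over $t$ lies in the image of
$$\pi_*\Theta_w\otimes k(t)\to H^0(\m[v]_t,\Theta_w).$$
These sections span, so the map is surjective. By cohomology and base change, near $t$ the sheaf $\pi_*\Theta_w$ is locally free and commutes with base change. The same holds for $\pi_*\Theta_v$. The map of vector bundles
$$\mathsf D:(\pi_*\Theta_w)^\vee\to\pi_*\Theta_v$$
is an isomorphism at $t$, hence near $t$.

For either theta bundle, $h^0$ and $\chi$ are now constant near $t$, and $h^i=0$ for $i\geq2$ by semicontinuity. So $h^1$ is constant as well. By flatness, $t$ is a specialization of a point $t'$ of characteristic zero. The Picard lattice at $t'$ embeds in the one at $t$, so $t'$ also satisfies the hypothesis of Theorem \ref{sheaves}. By Section \ref{mindeg}, $h^1=0$ and $h^0=\binom{a+b}{a}$ at $t'$, and therefore near $t$. This completes the proofs of Theorems \ref{sheaves} and 1A. \qed

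\end{document}
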